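# Hilbert–Kunz functions as class numbers: a disproof of Greenberg's polynomial conjecture for ℤ_p^d-extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg conjectured that the exponent $e_n$ of $p$ in the class number of the $n$-th layer of a $\mathbb Z_p^d$-extension is eventually a polynomial in $p^n$ and $n$. We show that this is false for number fields, for every prime $p$ and every $d\ge2$. For odd $p$, the Hilbert–Kunz function of every isolated complete intersection singularity over $\mathbb F_p$ occurs as $e_n-1$ for large $n$. As a consequence, $e_n$ can be asymptotic to an irrational multiple of $p^{3n}$.

## 1. Introduction

Let $L_\infty/L$ be a $\mathbb Z_p^d$-extension of a number field, with group $\Gamma$. Let $L_n$ be the fixed field of $\Gamma^{p^n}$, and let $p^{e_n}$ be the exact power of $p$ dividing its class number.

**Conjecture** (Greenberg; see [CM, §7] and [W, Conjecture 1.1]). *There is a polynomial $P\in\mathbb Q[X,Y]$ of total degree at most $d$ with $e_n=P(p^n,n)$ for all large $n$.*

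### Previous results

For $d=1$ this is Iwasawa's theorem [I1]. For $d\ge2$ the strongest general result is Monsky's refinement [M2] of the formula of Cuoco and Monsky [CM]:
$$e_n=(m_0p^n+\ell_0n+\alpha)\,p^{(d-1)n}+O(np^{(d-2)n}),\qquad m_0,\ell_0\in\mathbb Z,\ \alpha\in\mathbb R .$$

Cuoco and Monsky showed that a module-theoretic analogue of the conjecture fails, and they expected the conjecture to be false. Wan [W] proved it for function fields of characteristic $p$, and suggested that it should hold for number fields too. To my knowledge the number field case has remained open for every $d\geq 2$.

The difficulty is to show that a badly behaved module occurs in arithmetic. For $d=1$, Ozaki [O] realized prescribed finite modules and prescribed $\mu$-invariants.

### New results

**Theorem A.**

1. *Let $p$ be any prime and $d\ge2$. Put $(\delta,\nu)=(p+2,1)$ if $p$ is odd, and $(\delta,\nu)=(9,2)$ if $p=2$. Let $a_n$ be the least positive residue of $p^n$ modulo $\delta$. There is a $\mathbb Z_p^d$-extension of a number field with*
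$$e_n=\delta p^n-a_n(\delta-a_n)+\nu\qquad(n\gg0).$$
*Greenberg's conjecture is false for this extension. If $p$ is odd and $d\ge3$, the extension can be chosen to contain the cyclotomic $\mathbb Z_p$-extension.*

2. *There is a $\mathbb Z_5^4$-extension of a number field with $e_n=\frac{168}{61}125^n-\frac{107}{61}3^n+1$ for $n\gg0$.*

3. *For every sufficiently large $p$ there are an integer $d$ and a $\mathbb Z_p^d$-extension of a number field such that $e_n/p^{3n}$ tends to an irrational limit. Then $(e_n)$ satisfies no linear recurrence with constant coefficients.*

For $p=3$, part 1 reads $e_n=5\cdot3^n-4+(-1)^n$. Parts 2 and 3 show that allowing periodic coefficients does not repair the conjecture.

For odd $p$, these examples come from a realization theorem. We use the following notation.

- $\Omega=\mathbb F_p[[t_1,\dots,t_d]]$, with maximal ideal $\mathfrak m$. We identify $\Omega$ with $\mathbb F_p[[\Gamma]]$.
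- For a power $q$ of $p$, the ideal $I^{[q]}$ is generated by the $q$-th powers of the elements of $I$. Thus $\Omega_n:=\Omega/\mathfrak m^{[p^n]}=\mathbb F_p[\Gamma/\Gamma^{p^n}]$.
- The *Hilbert–Kunz function* of a quotient $R$ of $\Omega$ is $\mathrm{HK}_R(n)=\dim_{\mathbb F_p}R/\mathfrak m^{[p^n]}R$.
- $R=\Omega/(f_1,\dots,f_b)$ is an *isolated complete intersection* if the $f_i\in\mathfrak m$ form a regular sequence and, together with the $b\times b$ minors of their Jacobian matrix, generate an ideal containing a power of $\mathfrak m$.
- $A'(M)$ is the $p$-part of the class group of $\mathcal O_M[1/p]$, and $M^{\rm cyc}$ is the cyclotomic $\mathbb Z_p$-extension of $M$.

**Theorem B.** *Let $p$ be odd, let $b,d,N\ge1$, and let $f_1,\dots,f_b\in\mathfrak m$. There are a $\mathbb Z_p^d$-extension $L_\infty/L$ of a number field and elements $f_i'\equiv f_i \pmod{\mathfrak m^N}$ such that*
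$$A'(L_n)\cong\Omega_n/(f_1',\dots,f_b')\qquad\text{for all }n\ge0 .$$
*If $R=\Omega/(f_1,\dots,f_b)$ is an isolated complete intersection and $N$ is large enough, then moreover*
$$e_n=\mathrm{HK}_R(n)+1\qquad(n\gg0).$$
*The same formulas hold for the layers of $L_\infty L^{\rm cyc}/L$, which is a $\mathbb Z_p^{d+1}$-extension.*

We do not decide whether Monsky's constant $\alpha$ can be irrational, since in Theorem A(3) one has $d>4$. Our results say nothing about Greenberg's separate conjecture on pseudo-nullity.

### Method

Our method is related to Venjakob's approach to Iwasawa modules through free presentations [V, §§2.4, 4.1]. There the Fox–Lyndon resolution presents a Galois module by a matrix whose transpose governs the class groups and the norm-coherent units. Completely decomposed tame primes contribute modules induced from the trivial group.

Venjakob uses these presentations to study given modules up to pseudo-isomorphism. We use the Fox–Lyndon resolution for $p=2$ (§5), and for every $p$ we work in the opposite direction. Each completely split prime gives one row of a matrix over $\Omega$. We prescribe the rows by Chebotarev's theorem, and so prescribe a pseudo-null module.

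Ramifying completely split primes in an extension of degree $p$ is Iwasawa's device for producing $\mu>0$ [I2], developed in [O] and [HaM]. Proposition 4 turns its lower bound into an exact computation.

## 2. Two facts from local algebra

The first is the standard finite determinacy argument of Tougeron.

**Lemma 1.** *Let $\Omega/(f_1,\dots,f_b)$ be an isolated complete intersection. If $N$ is large and $f_i'\equiv f_i\pmod{\mathfrak m^N}$ for all $i$, then $\Omega/(f')\cong\Omega/(f)$.*

*Proof.* Let $\mathfrak d$ be the ideal generated by the Jacobian minors $D_j$. Choose $N$ with $\mathfrak m^N\subset\mathfrak m\cdot(f)+\mathfrak m^2\mathfrak d^2$. After multiplying the vector $f'$ by an invertible matrix, we may write
$$f'=f+\sum_{j,k} D_jD_k\eta_{jk},$$
where the vectors $\eta_{jk}$ have entries in $\mathfrak m^2$.

Choose matrices $M_j$ with $(\partial f/\partial t)M_j=D_j\cdot\mathrm{Id}$. For $y=\sum D_kM_jz_{jk}$, Taylor expansion gives
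$$f(t+y)=f+\sum_{j,k} D_jD_k\bigl(z_{jk}+Q_{jk}(z)\bigr),$$
where the $Q_{jk}$ are power series of order at least $2$ in $z$. Iteration solves $z=\eta-Q(z)$ with entries in $\mathfrak m^2$. Then $t\mapsto t+y$ is an automorphism carrying $f$ to $f'$. ∎

The second is a classical example; compare [M1].

**Lemma 2.** *Let $R=\mathbb F_p[[x,y]]/(x^\delta-y^\delta)$, and write $p^n=j\delta+a$ with $0<a<\delta$. Then $\mathrm{HK}_R(n)=\delta p^n-a(\delta-a)$.*

*Proof.* The ring $R$ is free of rank $\delta^2$ over $\mathbb F_p[[z]]$, where $z=x^\delta=y^\delta$. We have $(x^{p^n},y^{p^n})=z^j(x^a,y^a)$. Its colength is $j\delta^2+a^2$. ∎

## 3. Exact genus theory

Call a totally imaginary number field $F$ *$p$-simple* if it has exactly one prime $\mathfrak p$ above $p$ and its class number $h_F$ is prime to $p$.

**Lemma 3** (Iwasawa). *Let $F$ be $p$-simple, and let $M/F$ be a finite Galois $p$-extension unramified outside $p$. Then $\mathfrak p$ is totally ramified in $M$, and $M$ is $p$-simple.*

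*Proof.* A proper inertia group would lie in a normal subgroup of index $p$. This would give an unramified cyclic extension of $F$ of degree $p$, which is impossible. Now apply the same argument to the Hilbert $p$-class field of $M$. ∎

For a $p$-simple field $M$, put $U(M)=\mathcal O_M[1/p]^\times\otimes\mathbb F_p$. The valuation at the prime above $p$ gives a surjection $\mathrm{val}:U(M)\to\mathbb F_p$ with kernel $\mathcal O_M^\times\otimes\mathbb F_p$.

Fix a finite set $\Sigma$ of primes of $F$ not above $p$. For a $p$-simple field $M\supset F$, let $\tilde E(M)$ be its maximal elementary abelian $p$-extension unramified outside $\Sigma$. Let $E(M)$ be the maximal subextension in which the prime above $p$ splits completely. Write $\tilde C(M)$ and $C(M)$ for their Galois groups over $M$.

With $\kappa(u)$ denoting the residue field of $u$, class field theory gives
$$C(M)=\operatorname{coker}\Bigl(U(M)\to\bigoplus_{u\mid\Sigma}\kappa(u)^\times\otimes\mathbb F_p\Bigr).\tag{1}$$
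Likewise, $\tilde C(M)$ is the cokernel of the restriction of this map to $\ker(\mathrm{val})$.

**Proposition 4.** *Let $F$ be $p$-simple and let $F_\infty/F$ be a $\mathbb Z_p^d$-extension. Suppose that each $u\in\Sigma$ splits completely in $F_\infty$ and has $|\kappa(u)|\equiv1\pmod p$. Suppose also that there are $v,w\in\Sigma$ such that:*

- *(a) the map $U(F)\to F_{\mathfrak p}^\times\otimes\mathbb F_p$ is injective;*
- *(b) $C(F)$ has order $p$, the prime $v$ ramifies in $E(F)$, and $w$ is inert in $E(F)$ and unramified in $\tilde E(F)$;*
- *(c) $v$ is inert in the first layer of $F^{\rm cyc}$.*

*Then there is a cyclic extension $L/F$ of degree $p$ such that $LF_\infty/L$ is a $\mathbb Z_p^d$-extension and $LF_\infty F^{\rm cyc}/L$ is a $\mathbb Z_p^{d+1}$-extension. The layers $L_n$ of either tower satisfy*
$$A'(L_n)\cong C(F_n)\qquad(n\ge0).$$
*If $\tilde C(F_j)\ne C(F_j)$, then $e_n=\dim C(F_n)+1$ for all $n\ge j$.*

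*Proof.* **The field $L$.** Since $p\nmid h_F$, the $\mathbb F_p$-valued Galois characters unramified outside $\Sigma\cup\{\mathfrak p\}$ correspond to the $\mathbb F_p$-valued characters of $\mathcal O_{\mathfrak p}^\times\times\prod_{u\in\Sigma}\kappa(u)^\times$ that vanish on $\mathcal O_F^\times$. By (a), the components at $\Sigma$ can be prescribed arbitrarily. So there is a cyclic $L/F$ of degree $p$, unramified outside $\Sigma\cup\{\mathfrak p\}$ and ramified at every prime of $\Sigma$.

By (c), $v$ is inert in $F^{\rm cyc}$, so $F_\infty\cap F^{\rm cyc}=F$. Put $F^*=F_\infty F^{\rm cyc}$ and $L^*=LF^*$. Then
$$G:=\operatorname{Gal}(L^*/F)=\langle\sigma\rangle\times\Gamma\times\Gamma^+,$$
where the factors correspond to $L$, $F_\infty$ and $F^{\rm cyc}$. The Frobenius $\gamma_u\in\operatorname{Gal}(F^*/F)$ of each $u\in\Sigma$ lies in $\Gamma^+$, and $\gamma_v$ generates $\Gamma^+$.

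The prime $\mathfrak p$ is totally ramified in $L^*$. Otherwise some subextension of degree $p$ would be unramified at $\mathfrak p$, and so would lie in $\tilde E(F)$. By Lemma 3 it would not lie in $F^*$, so it would ramify at $w$. This contradicts (b).

**Descent.** Let $H$ be the maximal unramified abelian pro-$p$ extension of $L^*$ in which the prime above $p$ splits completely. Put $X=\operatorname{Gal}(H/L^*)$. A decomposition group above $\mathfrak p$ maps isomorphically onto $G$, and so gives a splitting
$$\operatorname{Gal}(H/F)=X\rtimes G.$$
For a finite extension $M/F$ inside $L^*$, the coinvariant group $X_{\operatorname{Gal}(L^*/M)}$ is therefore the group of the maximal abelian subextension $H_M$ of $H/M$ that is split above $p$.

If $M\supset L$, then $H/M$ is unramified outside $p$, and this group is $A'(M)$.

If $M\subset F^*$, this group is $C(M)$. Indeed, since $p\nmid h_M$, it is generated by the inertia groups above $\Sigma$, which have order at most $p$. Hence $H_M\subset E(M)$. Conversely, $E(M)L^*/L^*$ is unramified above $\Sigma$, because tame inertia is cyclic and $L/F$ ramifies at all of $\Sigma$. Hence $E(M)\subset H$, and $E(M)=H_M$.

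**The action of $\sigma$ and $\Gamma^+$.** Let $\mathfrak M$ be the maximal ideal of $\mathbb Z_p[[G]]$. The group $X/\mathfrak MX=C(F)$ has order $p$, so $X$ is a cyclic module.

Above $u\in\Sigma$, choose an inertia generator $(x_u,\sigma)$ and a Frobenius element $(y_u,\gamma_u)$ in the same decomposition group. They commute, because inertia has order $p$ and $|\kappa(u)|\equiv1\pmod p$. This means
$$(\sigma-1)y_u=(\gamma_u-1)x_u .$$
By (b), each of $x_v$ and $y_w$ generates $X$, and $x_w\in\mathfrak MX$. Therefore
$$(\gamma_v-1)X\subset(\sigma-1)X\subset(\gamma_w-1)\mathfrak MX\subset\mathfrak M(\gamma_v-1)X .$$
By Nakayama's lemma, all these modules vanish. So $\sigma$ and $\Gamma^+$ act trivially on $X$. In either tower we obtain $A'(L_n)=X_{\Gamma^{p^n}}=C(F_n)$.

**The full class group.** The group $A'(L_n)$ is the $p$-class group modulo the class of the unique prime $\mathfrak P$ above $p$. The ideal $\mathfrak P^p$ comes from the $p$-simple field $L_n\cap F^*$. So the class of $\mathfrak P$ in the $p$-class group has order at most $p$.

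Suppose $\tilde C(F_j)\ne C(F_j)$ and $n\ge j$. The extension $\tilde E(F_j)L_n/L_n$ is unramified, by the tame inertia argument above. The prime $\mathfrak P$ does not split completely in it, since $L_n/F_j$ is totally ramified above $p$. So the class of $\mathfrak P$ has order exactly $p$. ∎

## 4. Proof of Theorem B

In this section $p$ is odd.

**Lemma 5.** *Let $M/M_0$ be a finite Galois $p$-extension of $p$-simple fields, unramified outside $p$, with $\mu_p\not\subset M_0$. Then $\dim U(M)=[M:\mathbb Q]/2$, and the Galois invariants of $U(M)$ are $U(M_0)$. An equivariant linear map on $U(M)$ is injective if it is injective on $U(M_0)$.*

*Proof.* We have $\mu_p\not\subset M$, so the dimension follows from the unit theorem. Hilbert 90 identifies the invariants of $M^\times\otimes\mathbb F_p$ with $M_0^\times\otimes\mathbb F_p$. An element of $M_0^\times$ whose class lies in $U(M)$ has all its valuations outside $p$ divisible by $p$. As $p\nmid h_{M_0}$, its class lies in $U(M_0)$. Finally, a nonzero representation of a finite $p$-group over $\mathbb F_p$ has nonzero invariants. ∎

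**Lemma 6.** *Let $M$ be a number field with $M\cap\mathbb Q(\mu_p)=\mathbb Q$, and let $c$ be an automorphism of $M$ of order $2$. Let $W\subset M^\times\otimes\mathbb F_p$ be a finite $c$-stable subspace, and let $\lambda:W\to\mathbb F_p$ be linear with $\lambda\circ c=\lambda$. There are infinitely many primes $\mathfrak q$ of $M$ such that:*

- *$c\mathfrak q=\mathfrak q$, and $\mathfrak q$ is inert in the first layer of $M^{\rm cyc}$;*
- *some surjection $\lambda_{\mathfrak q}:\kappa(\mathfrak q)^\times\to\mathbb F_p$ induces $\lambda$ on $W$.*

*Proof.* Let $M_0$ be the fixed field of $c$, and put $M'=M(\mu_p,W^{1/p})$. Fix an isomorphism $\mu_p\cong\mathbb F_p$. Kummer theory identifies $\operatorname{Gal}(M'/M(\mu_p))$ with the dual space $W^*$.

Extend $c$ to $M(\mu_p)$ by the identity on $\mu_p$. Since $|W^*|$ is odd, it extends further to an involution $\tilde c$ of $M'$. This involution commutes with $\lambda$. So $\varphi=\tilde c\cdot(\lambda/2)$ satisfies $\varphi^2=\lambda$.

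The group $\operatorname{Gal}(M(\mu_p)/M)$ acts on $W^*$ by the nontrivial cyclotomic character. Hence $\operatorname{Gal}(M'/M)$ has no quotient of order $p$. So $M'$ is linearly disjoint over $M_0$ from the first layer $M_1$ of $M_0^{\rm cyc}$.

By Chebotarev's theorem, infinitely many primes of $M'M_1$ have Frobenius over $M_0$ equal to $\varphi$ on $M'$ and nontrivial on $M_1$. Take their restrictions to $M$, and let $\lambda_{\mathfrak q}$ be the $p$-th power residue symbol. ∎

We always choose these primes away from $p$ and unramified over $\mathbb Q$. From now on, $c$ is complex conjugation.

### Step 1: the tower

Let $k=\mathbb Q(i)$ if $p\equiv3\pmod4$, and let $k=\mathbb Q(\sqrt{-p})$ if $p\equiv1\pmod4$. In the second case, Dirichlet's class number formula gives $h_k\le(p-1)/2$. In both cases $k$ is $p$-simple, $k\cap\mathbb Q(\mu_p)=\mathbb Q$, and the completion of $k$ above $p$ does not contain $\mu_p$.

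Let $K^+$ be a layer of $\mathbb Q^{\rm cyc}$ of degree $r\ge\max(b,d)$, and put $K=kK^+$. The minus part of the local units of $K$ above $p$ has rank $r$. The minus part of the global units is finite. By class field theory, $K$ has a $\mathbb Z_p^d$-extension $K_\infty$, Galois over $K^+$, on whose group $c$ acts by inversion.

Let $k_1$ be the first layer of the anticyclotomic $\mathbb Z_p$-extension of $k$. Put
$$F=K^+k_1,\qquad F_\infty=FK_\infty,\qquad \Gamma=\operatorname{Gal}(F_\infty/F)\cong\mathbb Z_p^d .$$
The field $F$ is Galois over $\mathbb Q$, and $\Delta=\operatorname{Gal}(F/k)=\Delta^+\times\Delta^-$. Here $|\Delta^+|=r$, $|\Delta^-|=p$, and $c$ acts on $\Delta^\pm$ by $\pm1$. Each $F_n$ is $p$-simple, and $F_n\cap\mathbb Q(\mu_p)=\mathbb Q$.

The group $\operatorname{Gal}(F_\infty/K)$ is abelian and is inverted by $c$. So every element of $\operatorname{Gal}(F_\infty/K^+)$ outside it has order $2$. Decomposition groups of unramified primes are procyclic, and we conclude:

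> $(*)$ A prime of $F$ that is prime to $p$, unramified over $\mathbb Q$, and fixed by a conjugate of $c$ splits completely in $F_\infty$.

The space $U(k)$ is spanned by $p$, which is not a $p$-th power in the completion of $k$. It is not a $p$-th power in the Galois extension $F_{\mathfrak p}$ either, because $\mu_p\not\subset F_{\mathfrak p}$. Lemma 5 now gives hypothesis (a) of Proposition 4.

### Step 2: a norm-coherent basis of the $p$-units

Apply Lemma 6 to $M=F$, $W=\langle p\rangle$ and $\lambda(p)=1$. Call the resulting prime $w$. The $\Delta$-linear map
$$U(F)\to\mathbb F_p[\Delta],\qquad x\mapsto\sum_{g\in\Delta}\lambda_w(g^{-1}x)\,g\tag{2}$$
does not kill $p$. By Lemma 5 it is bijective. The functionals $\lambda_{gw}:=\lambda_w\circ g^{-1}$ are thus linearly independent, so the primes $gw$ are distinct. They split completely in $F_\infty$ by $(*)$.

Let $u$ be any completely split prime with a surjection $\lambda_u:\kappa(u)^\times\to\mathbb F_p$. Choose a prime of $F_\infty$ above $u$. Its residue field is $\kappa(u)$, so $\lambda_u$ is defined on every $U(F_n)$. The part above $u$ of the map in (1) is then
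$$\rho_u:U(F_n)\to\Omega_n,\qquad x\mapsto\sum_{\gamma\in\Gamma/\Gamma^{p^n}}\lambda_u(\gamma^{-1}x)\,\gamma .$$
These maps are $\Omega$-linear and compatible with norms.

By (2), the map $(\rho_{gw})_{g}:U(F_n)\to\bigoplus_{g\in\Delta}\Omega_n$ is injective on $U(F)$. By Lemma 5 it is bijective. Let $(\varepsilon_{g,n})_{g\in\Delta}$ be the inverse image of the standard basis. These bases are compatible with norms.

The functional $\mathrm{val}$ is $\Delta$-invariant on $U(F)$, so it takes the same nonzero value on all $\varepsilon_{g,0}$. It is also preserved by the norm from $F_n$ to $F$. Hence
$$\ker(\mathrm{val})=\Bigl\{\sum_g z_g\varepsilon_{g,n}:\ \sum_g z_g\in\mathfrak m\Bigr\}.\tag{3}$$

### Step 3: prescribing the last row

Choose distinct elements $g_1,\dots,g_b$ in one nontrivial coset of $\Delta^+$, and let $B$ be the set of them. Then $1\notin B$ and $B\cap cBc=\emptyset$. This disjointness will let us prescribe arbitrary $f_i$, despite the symmetry required in Lemma 6.

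Fix $m$ with $p^m\ge N$, and put $V_g=\Omega_m\varepsilon_{g,m}$. This submodule consists of the elements of $U(F_m)$ that are $p$-th power residues at all primes above $g'w$, for every $g'\ne g$. Since $cw=w$, it follows that $cV_g=V_{cgc}$.

Define a $c$-invariant functional $\lambda$ on $U(F_m)=\bigoplus_g V_g$ as follows.

- On $V_{g_i}$, let $\lambda(z\varepsilon_{g_i,m})$ be the coefficient of the identity element in $zf_i\in\mathbb F_p[\Gamma/\Gamma^{p^m}]$.
- On $V_{cg_ic}$, put $\lambda(x)=\lambda(cx)$.
- On all other $V_g$, put $\lambda=0$.

Since $f_i\in\mathfrak m$, the functional $\lambda$ vanishes on $U(F)=\bigoplus_g V_g^\Gamma$.

Let $\beta$ be the product of a generator of $w^{h_F}$ and its complex conjugate. Then $c\beta=\beta$ and $(\beta)=w^{2h_F}$. The class of $\beta$ does not lie in $U(F_m)$, so we may extend $\lambda$ by $\lambda(\beta)=1$.

Apply Lemma 6 to $M=F_m$ and $W=U(F_m)\oplus\langle\beta\rangle$. We obtain a prime $\mathfrak q$ above a prime $v$ of $F$, which we take distinct from all $gw$. By $(*)$, $v$ splits completely in $F_\infty$.

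Define $\rho_v$ using $\lambda_v=\lambda_{\mathfrak q}$ and a prime of $F_\infty$ above $\mathfrak q$. Put
$$f_i'=\bigl(\rho_v(\varepsilon_{g_i,n})\bigr)_n\in\varprojlim_n\Omega_n=\Omega .$$
By construction $f_i'=f_i$ in $\Omega_m$. So $f_i'\equiv f_i\pmod{\mathfrak m^N}$.

### Step 4: the class groups

Take $\Sigma=\{v\}\cup\{gw:g\notin B\}$. In (1), each basis element $\varepsilon_{g,n}$ with $g\notin B$ eliminates the summand above $gw$. Using (3) and $B\ne\emptyset$, we get
$$C(F_n)=\Omega_n/(f_1',\dots,f_b'),\qquad \tilde C(F_n)=\Omega_n/J\Omega_n,$$
where $J=\{\sum z_if_i':\sum z_i\in\mathfrak m\}$.

For $n=0$ both groups have order $p$. Since $\lambda_v$ vanishes on $U(F)$, formula (1) for the set $\{v\}$ gives an extension of degree $p$ that is ramified only at $v$ and split at $\mathfrak p$. This extension must be $E(F)=\tilde E(F)$. The prime $w$ is inert in it, because $\lambda_v(\beta)\ne0$. This proves (b).

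The action of $c$ shows that $F_m\cap F^{\rm cyc}=F$. So (c) follows from the choice of $\mathfrak q$. Proposition 4 now gives the first assertion of Theorem B, for both towers.

Finally, let $R$ be an isolated complete intersection and take $N$ as in Lemma 1. Then $\Omega/(f')\cong R$, so $f'$ is a regular sequence. Every relation among the $f_i'$ therefore has its coefficients in $\mathfrak m$, and so $f_1'\notin J$. By Krull's intersection theorem, $f_1'\notin J+\mathfrak m^{[p^j]}$ for large $j$. Thus $\tilde C(F_j)\ne C(F_j)$, and $e_n=\mathrm{HK}_R(n)+1$ for $n\ge j$. ∎

## 5. The prime 2

Here an automorphism of order $3$ replaces complex conjugation, and we use the Fox–Lyndon resolution directly.

**Proposition 7.** *Let $p=2$ and $s\ge1$. The hypotheses of Proposition 4 can be satisfied with $d=2s$ and $\tilde C(F)\ne C(F)$, in such a way that*
$$\dim C(F_n)=9\cdot2^n-a_n(9-a_n)+1\qquad(n\gg0).$$

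*Proof.* **The base field.** Let $K$ be a cyclotomic field of $2$-power conductor and degree $2r$, with $r\ge\max(s,2)$. Put $F=K(\zeta_7+\zeta_7^{-1})$.

The field $\mathbb Q(i,\zeta_7+\zeta_7^{-1})$ has one prime above $2$. It has class number $1$, because its ramified quadratic extension $\mathbb Q(\mu_{28})$ does [Wa, Theorem 11.1]. By Lemma 3, both $F$ and $K$ are $2$-simple. If $x\in U(F)$ is a square in $F_{\mathfrak p}$, then $F(\sqrt x)/F$ is unramified, hence trivial. This proves (a).

Let $\mathcal F$ be the maximal pro-$2$ extension of $F$ unramified outside $2$, and put $\Phi=\operatorname{Gal}(\mathcal F/F)$. For a finite Galois extension $M/F$ inside $\mathcal F$, Kummer theory gives
$$\operatorname{Gal}(\mathcal F/M)^{\rm ab}\otimes\mathbb F_2=U(M)^* .$$

The group $H^2(\Phi,\mathbb F_2)$ embeds in $H^2(\mathcal O_F[1/2],\mu_2)$. The latter vanishes, because $h_F$ is odd and $\operatorname{Br}(\mathcal O_F[1/2])=0$; see [NSW, Ch. VIII, §3]. So $\Phi$ is a free pro-$2$ group of rank $\dim U(F)=3r+1$.

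Let $\theta$ generate $\operatorname{Gal}(F/K)$. Since $\dim U(K)=r+1$, we have $\Phi^{\rm ab}=P\oplus P'$ with the following properties. The summand $P$ is fixed by $\theta$ and has rank $r+1$. The summand $P'$ is free of rank $r$ over $\mathbb Z_2[\omega]$, with $\theta$ acting as a primitive cube root of unity $\omega$.

**The tower.** All primes chosen below are prime to $14$. The functional $\mathrm{val}\in U(F)^*$ lies in $P/2P$. Choose a basis of $P/2P$ containing $\mathrm{val}$ and a second element that acts nontrivially on the first layer of $F^{\rm cyc}$.

For $z\in P/2P$ we have $(\theta z)^3=z$. So Chebotarev's theorem realizes this basis by the Frobenius elements of $r+1$ primes of $F$ that are inert over $K$. Their Frobenius elements in $\Phi^{\rm ab}$ are fixed by $\theta$, and hence form a basis of $P$. Let $w'$ be the prime corresponding to $\mathrm{val}$, let $w''$ correspond to the second element, and let $w$ be a third of these primes.

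Choose also $r-s$ primes $u_j$ whose Frobenius elements project to part of a $\mathbb Z_2[\omega]$-basis of $P'$. Let $\Sigma_0$ consist of the $r+1$ inert primes and all $u_j$ and $\theta u_j$.

Choose Frobenius elements $\varphi_u\in\Phi$ for $u\in\Sigma_0$. Their images form a basis of a $\theta$-stable direct summand of $\Phi^{\rm ab}$, with quotient $\Gamma\cong\mathbb Z_2[\omega]^s$. This defines a $\mathbb Z_2^{2s}$-extension $F_\infty/F$ in which $\Sigma_0$ splits completely. Lift $\theta$ to an element of order $3$ in the decomposition group over $K$ that contains $\varphi_{w''}$. Then $\theta$ commutes with $\varphi_{w''}$.

**The resolution.** Let $g_1,\dots,g_s\in\Phi$ lift a $\mathbb Z_2[\omega]$-basis of $\Gamma$. Put $x_i=g_i\theta(g_i)^{-1}$ and $y_i=\theta(x_i)$, so that $\theta(y_i)=(x_iy_i)^{-1}$. Since $1-\omega$ is a unit, the elements $\varphi_u,x_i,y_i$ form a basis of $\Phi$. In $\Omega$, put $t_{2i-1}=x_i-1$ and $t_{2i}=y_i-1$.

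Let $Z=\operatorname{Gal}(\mathcal F/F_\infty)^{\rm ab}\otimes\mathbb F_2$. Fox derivatives give an exact sequence ([V, §2.4], [NSW, Ch. V, §6])
$$0\to Z\to\Omega^{\Sigma_0}\oplus\Omega^{2s}\to\Omega,\qquad (z',z)\mapsto\sum_j z_jt_j .$$
They also give compatible embeddings $U(F_n)^*\hookrightarrow\Omega_n^{\Sigma_0}\oplus\Omega_n^{2s}$. By exactness of the Koszul complex,
$$Z=\Omega^{\Sigma_0}\oplus\{\Theta t:\ \Theta\text{ an alternating }2s\times2s\text{ matrix over }\Omega\}.$$

The $\varphi_u$ are the standard basis of the first summand. The commutator $\kappa_i=x_iy_ix_i^{-1}y_i^{-1}$ has entries $t_{2i},t_{2i-1}$ in positions $2i-1,2i$, and zeros elsewhere. Its image $\theta(\kappa_i)=x_i^{-1}y_i^{-1}x_iy_i$ is conjugate to $\kappa_i$. Hence in $Z$ we have
$$(1+\theta+\theta^2)\kappa_i=b_i\kappa_i,$$
where $b_i$ is a sum of three group elements, and so is a unit of $\Omega$.

**The last prime.** The subring $\Omega'=\mathbb F_2[[t_1,t_2]]$ is $\theta$-stable and contains $b_1$. By averaging, it has coordinates $\xi,\eta$ with $\theta\xi=\eta$ and $\theta\eta=\xi+\eta$. Reading $\omega$ in $\mathbb F_4$, put
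$$f=(\xi+\omega\eta)^9+(\xi+\omega^2\eta)^9\in\Omega' .$$
This element is $\theta$-invariant. Over $\mathbb F_4$ it is the curve of Lemma 2 with $\delta=9$. The element
$$z_0=\varphi_{w''}+fb_1\kappa_1+b_2\kappa_2+\dots+b_s\kappa_s\in Z$$
is also $\theta$-invariant.

Since $1+\theta+\theta^2$ kills $\Gamma$, cubing defines a continuous map $\Phi\theta\to Z$. If $\tilde z_0$ lifts $z_0$, this map sends $\tilde z_0\theta$ to $3z_0=z_0$.

Let $\beta\in K$ generate the $h_K$-th power of the prime below $w$. The field $K(\sqrt\beta)$ ramifies at that prime, so it is linearly disjoint from $\mathcal F$ over $K$. By Chebotarev's theorem, for any $N\ge1$ there is a prime $v\notin\Sigma_0$ of $F$, inert over $K$, such that:

- $v$ splits completely in $F_\infty$, and $\varphi_v\equiv z_0\pmod{\mathfrak m^NZ}$;
- $\beta$ is a square modulo exactly one of $v$ and $w''$.

For the second condition, note that a cubic extension of residue fields does not change whether $\beta$ is a square. Put $\Sigma=\Sigma_0\cup\{v\}$.

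**Hypotheses (b) and (c).** By (1), a character of $C(F)$ is determined by its ramification set. The sets that occur are the subsets of $\Sigma$ whose Frobenius elements sum to $0$ in $U(F)^*$. For $\tilde C(F)$, the sum may be $0$ or $\mathrm{val}$.

In $U(F)^*$ the $\varphi_u$ with $u\in\Sigma_0$ are independent, while $\varphi_v=\varphi_{w''}$ and $\varphi_{w'}=\mathrm{val}$. So $E(F)$ is quadratic and ramified exactly at $v$ and $w''$. The field $\tilde E(F)$ has degree $4$ and is unramified at $w$. The condition on $\beta$ makes $w$ inert in $E(F)$. This proves (b), and shows that $\tilde C(F)\ne C(F)$. The choice of $w''$ gives (c).

**The dimension.** Let $\Theta t$ be the second component of $\varphi_v$, and let $I$ be the ideal generated by its entries. The dual of the map in (1) is the Frobenius map $\Omega_n^\Sigma\to U(F_n)^*$. Its kernel is isomorphic to the annihilator of $I$ in $\Omega_n$. As the group algebra $\Omega_n$ is self-dual,
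$$\dim C(F_n)=\dim\Omega_n/I\Omega_n.$$

We may take $\Theta$ congruent modulo $\mathfrak m^N$ to the block diagonal matrix whose blocks are $fb_1,b_2,\dots,b_s$ times $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Its lower right block of size $2s-2$ is invertible. Passing to the Schur complement, which is again alternating, gives
$$I=(f't_1,\ f't_2,\ t_3',\dots,t_{2s}'),$$
with $f'\equiv fb_1\pmod{\mathfrak m^N}$ and $t_j'\equiv t_j\pmod{\mathfrak m^{N+1}}$.

Hence $\Omega/I\cong\Omega'/(f''t_1,f''t_2)$, where $f''\equiv fb_1$ modulo $(t_1,t_2)^N$. For large $N$, Lemma 1 gives $\Omega'/(f'')\cong\Omega'/(f)$. For large $n$ we have $f''\notin(t_1,t_2)^{[2^n]}$, and then
$$\dim C(F_n)=\mathrm{HK}_{\Omega'/(f)}(n)+1.$$
Lemma 2 finishes the proof. ∎

## 6. An isolated complete intersection with irrational multiplicity

Let $I$ be primary to the maximal ideal of a Noetherian local ring $R$ of characteristic $p$. Monsky [M1] proved that the limit
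$$e_{\rm HK}(I)=\lim_{q\to\infty}\ell(R/I^{[q]})/q^{\dim R}$$
exists. Brenner [B] found irrational values using K3 surfaces. Truong [T] has given irrational values for hypersurfaces with non-isolated singularities in characteristic $2$.

For Theorem B we need the maximal ideal of an isolated complete intersection over an odd prime field. Proposition 8 is a self-contained variant of Brenner's argument; compare also [Vr]. Proposition 10 then passes to the maximal ideal while keeping the singularity isolated.

**Proposition 8.** *For all large $p$, some three-dimensional isolated hypersurface singularity over $\mathbb F_p$ has an ideal $I$, primary to the maximal ideal, with $e_{\rm HK}(I)\notin\mathbb Q$.*

*Proof.* **The surface.** Following Wehler [We], let $Y\subset\mathbb P^2\times\mathbb P^2$ be cut out by $\sum x_iy_i$ and a form of bidegree $(2,2)$. For a general form over $\mathbb Q$, the surface $Y$ is a smooth K3 surface. Both projections to $\mathbb P^2$ are finite, because an infinite fibre over a given point imposes three conditions on the form. Reduce such a surface modulo a large odd prime $p$.

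Let $H_1,H_2$ be the two hyperplane classes. They are ample, with $H_1^2=H_2^2=2$ and $H_1H_2=4$. The covering involutions satisfy
$$\sigma_1^*H_2=4H_1-H_2,\qquad \sigma_2^*H_1=4H_2-H_1 .$$
Define $D_0=H_1$, $D_1=H_2$ and $D_{j+1}=4D_j-D_{j-1}$ for $j\in\mathbb Z$. The involutions send $D_j$ to $D_{-j}$ and to $D_{2-j}$, so every $D_j$ is ample. As $j\to\pm\infty$, the rays of the $D_j$ approach the two isotropic rays. Hence, in the span of $H_1$ and $H_2$, every class of positive square is ample or anti-ample.

On a K3 surface in any characteristic, ample line bundles have no higher cohomology [Hu, Ch. 2, Prop. 3.1]. By duality, $H^1$ vanishes for every class of positive square in this span. A class of negative square in the span is orthogonal to an ample class, so it has $h^0=h^2=0$. Riemann–Roch now gives
$$h^1(mH_1-qH_2)=\begin{cases}3q^2-(m-2q)^2-2,&|m-2q|<\sqrt3\,q,\\0,&\text{otherwise.}\end{cases}$$
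Therefore
$$\tau:=\sum_m h^1(mH_1-qH_2)=4\sqrt3\,q^3+O(q^2).$$

**The ideals.** The ring $R=\bigoplus_m H^0(Y,mH_1)$ is $\mathbb F_p[x_0,x_1,x_2,z]/(z^2-g)$ for a smooth sextic $g$. So it has an isolated singularity.

Choose $C\in|H_2|$. The class $4H_1-C\sim\sigma_1^*H_2$ is generated by three sections. They give elements $g_1,g_2,g_3\in R_4$ that generate the ideal sheaf of $C$. Put $J=(g_1,g_2,g_3)$. Choose forms $u,v\in R$ of the same degree $D\ge12$ with no common zero on $C$. Put
$$I_1=J+(u,v),\qquad I_2=J+(u,v)^2.$$

Fix a power $q$ of $p$, and consider the natural map
$$M:=R/J^{[q]}\longrightarrow M^\sharp:=\bigoplus_{m\in\mathbb Z}H^0(qC,\mathcal O(mH_1)).$$
Its cokernel is $\bigoplus_m H^1(Y,mH_1-qC)$. This has length $\tau$ and lies in degrees $0<m<4q$.

Its kernel vanishes in degrees $m\ge12q$. To see this, use the exact Koszul complex of the $g_i^q$:
$$0\to\mathcal O((m-12q)H_1+2qC)\to\mathcal O((m-8q)H_1+qC)^3\to\mathcal O((m-4q)H_1)^3\to\mathcal O(mH_1-qC)\to0 .$$
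For $m\ge12q$ the line bundles in the first two terms are ample. So the last map is surjective on global sections, as required.

**The lengths.** Let $A=\mathbb F_p[u^q,v^q]$ and $\mathfrak n=(u^q,v^q)\subset A$. The graded $A$-module $M^\sharp$ is finitely generated and has depth $2$, so it is free. Its Hilbert function is asymptotic to $4qm$, so its rank is $\rho=4q(Dq)^2$.

For degree reasons, $\mathfrak n$ kills the cokernel of $M\to M^\sharp$. The image of $M$ is therefore isomorphic to $\mathfrak n^{\oplus\tau}\oplus A^{\rho-\tau}$. The submodule $\mathfrak nM$ lies in degrees at least $12q$, so it meets the kernel trivially. Hence
$$\ell(R/I_2^{[q]})-\ell(R/I_1^{[q]})=\dim\mathfrak nM/\mathfrak n^2M=3\tau+2(\rho-\tau)=2\rho+\tau .$$
After completing $R$, we get $e_{\rm HK}(I_2)-e_{\rm HK}(I_1)=8D^2+4\sqrt3$. So one of the two multiplicities is irrational. ∎

The next lemma is a local Bertini theorem. The use of $p$-th powers is borrowed from Poonen [P].

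**Lemma 9.** *Let $S=\mathbb F_p[[z_1,\dots,z_m]]$, let $\mathfrak a$ be a proper ideal, and let $f_1,\dots,f_j,g\in S$. Let $V$ be the set of primes that contain all the $f_i$ but do not contain $\mathfrak a$. Suppose the gradients $\nabla f_i$ are linearly independent at every point of $V$. Then there is $h\equiv g\pmod{\mathfrak a}$ such that $\nabla f_1,\dots,\nabla f_j,\nabla h$ are linearly independent at every point of $V$.*

*Proof.* We seek $h=g+\sum b_i^pz_i$ with $b_i\in\mathfrak a$. Then $\nabla h=\nabla g+(b_i^p)_i$.

Introduce variables $c_1,\dots,c_m$. Let $Z_0\subset\operatorname{Spec}S[[c]]$ be the locally closed set of primes over $V$ at which $\nabla g+(c_i^p)_i$ lies in the span of the $\nabla f_i$.

Every $\mathfrak Q\in Z_0$ has height at least $m$. Indeed, $\mathfrak q=\mathfrak Q\cap S$ has height at least $j$, by the hypothesis on the gradients. In the affine $m$-space over $\kappa(\mathfrak q)$, our condition defines the inverse image of a $j$-dimensional affine subspace under the finite map $(c_i)\mapsto(c_i^p)$. So $\mathfrak Q\cap S[c]$ has height at least $j+(m-j)$. The claim follows because $S[c]\to S[[c]]$ is flat.

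We now choose $b_1,\dots,b_m$ in turn, and put $Z_i=Z_{i-1}\cap V(c_i-b_i)$. By prime avoidance, some $a\in\mathfrak a$ lies in none of the finitely many minimal members of $Z_{i-1}$. Each such prime contains at most one of the elements $c_i-a^l$ with $l\ge1$. So we can take $b_i=a^l$ with $c_i-b_i$ in none of them.

By induction, all members of $Z_i$ have height at least $m+i$. The only prime of height $2m$ is the maximal ideal, which contains $\mathfrak a$. Hence $Z_m$ is empty, which is the assertion. ∎

**Proposition 10.** *Let $R=\Omega/(f)$ be an isolated complete intersection, and let $I$ be primary to its maximal ideal. There is an isolated complete intersection $(R',\mathfrak m')$ over $\mathbb F_p$, of the same dimension, such that $e_{\rm HK}(\mathfrak m')/e_{\rm HK}(I)$ is an integral power of $p$.*

*Proof.* Let $g_1,\dots,g_s\in\mathfrak m$ generate $I$. Choose a power $q_0$ of $p$ with $\mathfrak m^{[q_0]}R\subset I$. Put $S=\Omega[[y_1,\dots,y_s]]$ and $\mathfrak a=\mathfrak m^{[q_0]}S$.

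Applying Lemma 9 repeatedly, we find
$$h_i\equiv y_i^{q_0}-g_i\pmod{\mathfrak a}\qquad(1\le i\le s)$$
such that the Jacobian of $(f,h)$ has full rank on $V(f,h)\setminus V(\mathfrak a)$. Put $R'=S/(f,h)$.

We have $R'/\mathfrak mR'=\mathbb F_p[[y]]/(y_1^{q_0},\dots,y_s^{q_0})$. So $h$ is a regular sequence on the closed fibre of $R\to R[[y]]$. It follows that $(f,h)$ is a regular sequence and that $R'$ is free of rank $q_0^s$ over $R$. The only prime of $R'$ containing $\mathfrak a$ is $\mathfrak m'$. Thus $R'$ is an isolated complete intersection.

The equations $h_i=0$ give $\mathfrak m'^{[q_0]}=IR'$. Therefore
$$\ell(R'/\mathfrak m'^{[q_0q]})=q_0^s\,\ell(R/I^{[q]})$$
for every $q$. Taking limits proves the proposition. ∎

## 7. Proof of Theorem A

**Part 1.** For odd $p$, apply Theorem B and Lemma 2 to
$$R=\Omega/(t_1^\delta-t_2^\delta,\ t_3,\dots,t_d).$$
This is an isolated complete intersection because $p\nmid\delta$. To include the cyclotomic extension when $d\ge3$, start with $d-1$ variables and use the last assertion of Theorem B.

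For $p=2$, combine Propositions 4 and 7. The two towers of Proposition 4 cover $d=2s$ and $d=2s+1$.

The sequence $a_n(\delta-a_n)$ is periodic. It takes the distinct values $\delta-1$ and $2(\delta-2)$ at $n=0$ and $n=1$. So $e_n-\delta p^n$ is bounded but not eventually constant. A bounded polynomial in $p^n$ and $n$ is constant. Hence $e_n$ is not eventually a polynomial in $p^n$ and $n$.

**Part 2.** Han and Monsky [HM] proved that the isolated singularity
$$R=\mathbb F_5[[t_1,\dots,t_4]]/(t_1^4+t_2^4+t_3^4+t_4^4)$$
has $\mathrm{HK}_R(n)=\frac{168}{61}125^n-\frac{107}{61}3^n$. Apply Theorem B.

**Part 3.** For large $p$, Propositions 8 and 10 give a three-dimensional isolated complete intersection over $\mathbb F_p$ whose maximal ideal has irrational Hilbert–Kunz multiplicity $\vartheta$. Theorem B gives a tower with $e_n/p^{3n}\to\vartheta$.

Suppose the integer sequence $(e_n)$ satisfied a linear recurrence with constant coefficients. Then $G(x)=\sum e_nx^n$ would lie in $\mathbb Q(x)$, and
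$$\vartheta=\lim_{x\uparrow p^{-3}}(1-p^3x)\,G(x)$$
would be rational. This is a contradiction. ∎
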